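# Ergodicity of the monodromy of a family of curves on character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monodromy group of every non-isotrivial algebraic family of curves of genus at least two acts ergodically on each component of the character variety of every compact semisimple group. This proves the density conjecture of Katzarkov, Pantev and Simpson for all semisimple groups. The same method settles Goldman's ergodicity conjecture for $SU(n)$ in the remaining genera. In genus one it holds for all boundary conditions. In genus zero the action on the irreducible locus is either ergodic or trivial.

## 1. Results

### Families of curves

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $G$ be a compact connected Lie group. Consider a smooth family of projective curves of genus $g$ over a smooth connected quasi-projective variety $T$. Its monodromy gives an action of $\pi_1(T)$ on $\mathfrak X(G)=\operatorname{Hom}(\pi_1\Sigma,G)/G$ and on the complex character variety $\mathfrak X(G_{\mathbb C})$.

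Katzarkov, Pantev and Simpson [KPS] conjectured that there is a Zariski dense orbit whenever the family is not isotrivial. Banerjee [Ba] observed that $G$ must be assumed semisimple. The best previous results concern special families.

- [KPS] proves density for $GL_n$ with $n$ odd, for hyperelliptic families and for high-degree Lefschetz pencils on surfaces with $b_1=0$.
- Pickrell and Xia [PX] prove ergodicity for the full mapping class group.
- [Ba] proves density and ergodicity for semisimple groups and Lefschetz pencils in $|kD|$, with $D$ very ample and $k\ge7$. That paper, from August 2026, describes the case of arbitrary families as wide open.

An action is *weakly mixing* if the diagonal action on the square of the space is ergodic. This implies ergodicity. All character varieties of compact groups carry their symplectic measure.

**Theorem A.** *Let $G$ be semisimple and let the family be non-isotrivial. Then $\pi_1(T)$ acts weakly mixingly on each connected component of $\mathfrak X(G)$. Almost every orbit is Zariski dense in the corresponding component of $\mathfrak X(G_{\mathbb C})$.*

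The theorem applies, for example, to Kodaira fibrations and to Teichmüller curves.

### Punctured spheres and tori

Now let $\Sigma$ have genus $g$ and $m\ge1$ punctures, with $2g-2+m>0$. Let $\Gamma$ be its pure mapping class group. Let $\mathfrak X$ be the space of classes of representations whose holonomies $A_1,\dots,A_m$ around the punctures lie in prescribed conjugacy classes.

Goldman [G2] conjectured that $\Gamma$ is ergodic on each component of $\mathfrak X$, where $m\ge4$ if $g=0$. He proved this when the simple factors of $G$ have rank one. Pickrell and Xia [PX] proved it for $g\ge2$, and for almost every boundary class on the one-holed torus. Goldman, Lawton and Xia [GLX] treated every class on the one-holed torus for $SU(3)$. In higher rank, genera zero and one have remained largely open [FGLM].

**Theorem B.** *Let $G=SU(n)$ and $g=1$. For all $n$, all $m$ and all boundary classes, $\Gamma$ acts weakly mixingly on $\mathfrak X$.*

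Let $n_i^{\max}$ be the largest multiplicity of an eigenvalue of $A_i$.

**Theorem C.** *Let $G=SU(n)$ and $g=0$. Suppose that the irreducible locus $M\subset\mathfrak X$ is nonempty and has positive dimension.*

1. *The action of $\Gamma$ on $M$ is weakly mixing or trivial. It is trivial exactly when the spectrum of $A_iA_j$ is constant on $M$ for all $i<j$.*
2. *Suppose that $m\ge4$ and no boundary class is central. The action is weakly mixing if $\sum_i n_i^{\max}\le(m-2)n$. This inequality holds whenever two classes have simple spectrum.*
3. *For $n=6$ and $m=4$ there are noncentral classes for which $\dim M=2$ and the action is trivial. Thus Goldman's conjecture fails in genus zero even if central classes are excluded.*

The locus $M$ has full measure when it is nonempty. Section 7 reduces the case $M=\emptyset$ to Theorem C.

I do not treat the other simple groups in genera zero and one. Nor do I address the further prediction of [KPS] about tangent actions at representations with finite image.

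### Method

The first step smooths an invariant function with the resolvent of a Laplacian. The resulting energy is bounded and plurisubharmonic on $T$, hence constant. This forces the smoothed function $v$ to Poisson commute with a quadratic Hitchin Hamiltonian on the cotangent bundle of the character variety. The step is modelled on the theorem of the fixed part and on Toledo's plurisubharmonicity of energy [To]. The quadratic Hitchin map is also used to study monodromy in [LL, LaL].

The second step resembles the action-angle duality of Fehér and Marshall [FM]. Their reduced phase space carries two Abelian Poisson algebras. Diagonalising the matrix that generates either algebra turns it into functions of action variables, with flows linear in the angles.

Here the two algebras are the functions of position and the Hitchin Hamiltonians. Our $v$ is a function of position. After we diagonalise the Higgs field, $v$ is invariant under a dense linear flow, so it is also a function of the actions. A function of both kinds is constant.

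## 2. Standard facts

We work in one of two settings.

- **Closed case.** Here $g\ge2$ and $G$ is semisimple. The space $M$ consists of the representations with stabiliser $Z(G)$ in one component of $\mathfrak X(G)$.
- **Punctured case.** Here $g\le1$ and $G=SU(n)$. The space $M$ is the irreducible locus, assumed nonempty and of positive dimension.

A complex structure on $\Sigma$ gives a compact curve $X$, with canonical bundle $K$ and divisor of punctures $D$. Write $(\ ,\ )$ for the Killing form, or for the trace form when $G=SU(n)$. We use the following facts [G2, Ra, MS, Bi, Zu, LL].

**(F1)** The space $M$ is a connected symplectic manifold of finite volume. It is open, dense and of full measure in its component. Write $\omega$ for its form and $2d$ for its dimension. The tangent space at $\rho$ is the image of $H^1_c(\Sigma,\mathfrak g_\rho)$ in $H^1(\Sigma,\mathfrak g_\rho)$.

**(F2)** Each $X$ identifies the component with an irreducible projective moduli space of semistable bundles, parabolic in the punctured case. The subset $M$ is smooth and Zariski open, and $\omega$ is a Kähler form. This construction is equivariant under mapping classes.

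Identify tangent and cotangent spaces by $\omega$. The $(1,0)$-covectors at $\rho$ then form the Hodge subspace $H^{1,0}$ of square-integrable holomorphic one-forms. These are the Higgs fields on the bundle. The Kähler norm of a class is the infimum of the $L^2$ norms of its compactly supported closed representatives.

**(F3)** For fixed $\rho$, the subspace $H^{1,0}$ varies holomorphically with $X$. Its derivative in the direction $\mu\in H^1(X,K^{-1}(-D))$ is a nonzero constant times the symmetric form
$$(\varphi,\psi)\longmapsto\langle\mu,(\varphi,\psi)\rangle .$$
Here $(\varphi,\psi)\in H^0(X,K^2(D))$, and the angle brackets denote Serre duality.

Let $p:T^*M\to M$ be the holomorphic cotangent bundle, and put
$$H_\mu(\varphi)=\tfrac12\langle\mu,(\varphi,\varphi)\rangle .$$
The Hitchin map $h$ sends $\varphi$ to its invariant polynomials. Let $B$ be the closure of its image.

## 3. A subharmonic energy

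**Proposition 1.** *Let $(M,\omega)$ be any symplectic manifold. Let $J_t$, $|t|<1$, be compatible almost complex structures whose spaces of $(1,0)$-covectors depend holomorphically on $t$ at each point. Let $\dot Z$ be the derivative of these spaces at $t=0$. For real $u\in L^2(M)$ put*
$$\mathcal E(t)=\inf_{v\in C_c^\infty(M,\mathbb R)}\Big(\tfrac12\int|dv|_t^2+\int(v-u)^2\Big),$$
*with integrals taken against the symplectic volume. Then $\mathcal E$ is real analytic and $\partial_t\partial_{\bar t}\mathcal E(0)\ge0$. If equality holds, the minimiser $v\in H^1_0(M)$ at $t=0$ satisfies $\dot Z\,\partial v=0$ almost everywhere.*

*Proof.* Work in a unitary frame for $J_0$. The $(1,0)$-covectors for $J_t$ form the graph of a symmetric matrix $Z_t$ of norm less than one. It is holomorphic in $t$, and $Z_0=0$. By Schwarz's lemma and Cauchy's estimates, all expansions below are uniform on $M$.

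Let $\alpha$ be a real covector whose $(1,0)$-part for $J_0$ is $a$. Its $(1,0)$-part for $J_t$ is $(z,Z_tz)$, where $a=z+\overline{Z_tz}$. Hence
$$z=a-\overline{Z_ta}+\bar Z_tZ_ta+O(|t|^3|a|),$$
and
$$\tfrac12|\alpha|_t^2=|z|^2-|Z_tz|^2=|a|^2-2\operatorname{Re}(a^{T}Z_ta)+2|t|^2|\dot Za|^2+O(|t|^3|a|^2).\tag{1}$$

Let $H^1_0$ be the completion of $C_c^\infty$ for the quadratic form
$$N(w)=\tfrac12\int|dw|_0^2+\int w^2 .$$
The Dirichlet forms are a real analytic family of bounded forms on this fixed Hilbert space. So $\mathcal E(t)$ and its minimiser depend analytically on $t$. Write the minimiser as $v+w$, with $w=O(|t|)$.

Put $\beta(v,w)=\int(\partial v)^T\dot Z\,\partial w$. By (1), up to a harmonic polynomial in $t$ and an error $O(|t|^3)$, the energy $\mathcal E(t)$ equals
$$2|t|^2\|\dot Z\partial v\|^2+\min_w\big(N(w)-4\operatorname{Re}\,(t\beta(v,w))\big).$$

Extend $N$ complex bilinearly. Choose the complex function $\eta\in H_0^1$ with $N(\eta,w)=\beta(v,w)$ for all $w$. The minimum is attained at $w=t\eta+\bar t\bar\eta$ and equals $-N(t\eta+\bar t\bar\eta)$. Therefore
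$$\partial_t\partial_{\bar t}\mathcal E(0)=2\|\dot Z\partial v\|^2-2N(\eta,\bar\eta).\tag{2}$$

For a compactly supported complex function $f$, the difference $|\partial f|^2-|\bar\partial f|^2$ is a constant multiple of the Poisson bracket $\{f,\bar f\}$. Its integral is zero. By approximation, $\|\partial\eta\|=\|\bar\partial\eta\|$. We thus have two expressions for the same number:
$$N(\eta,\bar\eta)=\|\bar\partial\eta\|^2+\|\eta\|^2,\qquad N(\eta,\bar\eta)=\beta(v,\bar\eta)=\langle\dot Z\partial v,\bar\partial\eta\rangle_{L^2}.$$
Substituting them in (2) gives
$$\partial_t\partial_{\bar t}\mathcal E(0)=2\|\dot Z\partial v-\bar\partial\eta\|^2+2\|\eta\|^2 .$$
This is nonnegative. If it vanishes, then $\eta=0$ and hence $\dot Z\partial v=0$. ∎

## 4. From positions to actions

Fix $X$ and a set of classes $\mu$. We say that **condition (D)** holds if almost every point of $T^*M$ has a neighbourhood $U$ in its Hitchin fibre with the following properties.

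1. $U$ is a Zariski open subset of an abelian variety $A$ of dimension $d$.
2. The morphism $p:U\to M$ is dominant.
3. The Hamiltonian vector fields of the $H_\mu$ are translation invariant on $A$, and their complex flows generate a dense subgroup.

Given property 1, property 2 holds if a general bundle has no nonzero nilpotent Higgs field. Indeed, on a general cotangent space $h$ is then a weighted homogeneous map that vanishes only at the origin. It is therefore finite, and so generically immersive. Thus the fibres of $h$ and $p$ are transverse at a general point.

**Proposition 2.** *Consider a family of curves, pointed in the punctured case, over a smooth connected quasi-projective variety $T$. Suppose that (D) holds for one fibre $X$ and the Kodaira–Spencer classes of the family at $X$. Then $\pi_1(T)$ acts weakly mixingly on $M$.*

*Proof.* We first show that a real function $v\in H^1_{\rm loc}(M)$ is constant if it satisfies, almost everywhere,
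$$\langle\mu,(\partial v,\varphi)\rangle=0\quad\text{for all Higgs fields }\varphi\text{ and all the given }\mu.\tag{3}$$

Replace $v$ by $\arctan v$, so that it is bounded. Equation (3) says that the Hamiltonian vector field of $H_\mu$ annihilates $v\circ p$. Its conjugate does too, since $v$ is real. By Fubini's theorem these equations hold weakly on almost every Hitchin fibre.

Take $U\subset A$ in such a fibre. The set $A\setminus U$ has real codimension at least two. It can therefore be cut off by functions whose gradients tend to zero in $L^1$. Since $v$ is bounded, the weak equations hold on all of $A$.

So $v\circ p$ is invariant under a dense subgroup of $A$, and is constant almost everywhere on $U$. The image $p(U)$ contains a dense Zariski open subset of $M$, and $p|_U$ maps null sets to null sets. Hence $v$ is constant.

Now let $u\in L^2(M\times M)$ be real and invariant. Give $M\times M$ the product Kähler structures. By (F3) and Proposition 1, the energy $\mathcal E$ is plurisubharmonic on the universal cover of $T$. It descends to $T$ because $u$ is invariant, and it satisfies $0\le\mathcal E\le\|u\|^2$. A bounded plurisubharmonic function extends to a smooth compactification of $T$, so it is constant.

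By the equality case of Proposition 1, the minimiser $v$ at $X$ satisfies (3) in each of its two variables. Hence $v$ is constant. Its Euler–Lagrange equation then gives $u=v$. ∎

Two lemmas will be used to check property 3.

**Lemma 3.** *Consider a holomorphic family of abelian varieties over a connected manifold, and holomorphic sections $\xi_i$ of its bundle of Lie algebras. Let $\mathcal W$ consist of the local flat sections of $H^1(\,\cdot\,,\mathbb Q)$ that annihilate all the complex lines $\mathbb C\xi_i$ identically. Then $\mathcal W$ is a local subsystem. If $\mathcal W=0$, these lines generate a dense subgroup of almost every fibre.*

*Proof.* The lines fail to generate a dense subgroup exactly when some nonzero rational class annihilates them. For a flat class this is a real analytic condition on the base. If it holds on an open set, it persists under continuation. Otherwise it holds only on a null set. There are countably many classes. ∎

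**Lemma 4.** *Let $S\subset\mathbb P^N$ be an irreducible surface. Let $\tilde S$ be a smooth connected projective surface with a morphism to $S$ that is generically a Galois cover, whose group $W$ acts on $\tilde S$. Let $V$ be an irreducible complex representation of $W$. For a general hyperplane, let $C\subset\tilde S$ be its preimage. Then the monodromy representation on*
$$H^1(C,V)^W\big/H^1(\tilde S,V)^W$$
*is irreducible or zero.*

*Proof.* The cover and $V$ define an irreducible local system on an open subset of $S$. Its intersection complex is a simple perverse sheaf on $\mathbb P^N$. The general stalk of its perverse Radon transform is $H^1(C,V)^W$.

Brylinski's theorem states that the Radon transform is an equivalence between the categories of perverse sheaves modulo constant ones on $\mathbb P^N$ and on its dual ([Br], [KW, Ch. IV]). So $H^1(C,V)^W$ has at most one nontrivial composition factor. By Deligne's semisimplicity and invariant cycle theorems [De], it is semisimple and its invariants are $H^1(\tilde S,V)^W$. ∎

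## 5. Proof of Theorem A

Let $\mathfrak t\subset\mathfrak g_{\mathbb C}$ be a Cartan subalgebra and $W$ the Weyl group. Let $I_1,\dots,I_r$ be basic invariants, of degrees $e_1\le\dots\le e_r$. We use the standard description of the Hitchin system [Hi, Fa, DP].

- The base is $B=\bigoplus_iH^0(X,K^{e_i})$. Each $b\in B$ is a section of $(\mathfrak t\otimes K)/W$, and its preimage in $\mathfrak t\otimes K$ is the cameral curve $C_b$.
- Over a dense Zariski open set $B^\circ$, the curve $C_b$ is smooth and connected.
- Over $B^\circ$, each component of $h^{-1}(b)$ is Zariski open in a torsor under an abelian variety. This variety is isogenous, in families, to the Prym variety, whose first cohomology is $\mathcal H_b=H^1(C_b,\mathfrak t)^W$.
- Hamiltonian vector fields identify $T_b^*B$ with the translation invariant vector fields.
- The nilpotent cone is Lagrangian, so a general bundle has no nonzero nilpotent Higgs field.

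Thus properties 1 and 2 of (D) hold.

**Lemma 5.** *If $\mathfrak g$ is simple, the local system $\mathcal H$ on $B^\circ$ is irreducible.*

*Proof.* Fix general $b_1,\dots,b_{r-1}$ and vary only $b_r$. It suffices to prove irreducibility on this slice.

Suppose first that $(g,e_r)\ne(2,2)$, so that $K^{e_r}$ is very ample. Its total space is the projective cone $S$ over $X$ with the vertex removed. The graphs of the sections $b_r$ are the hyperplane sections that miss the vertex.

The fixed sections embed this total space in $(\mathfrak t\otimes K)/W$. Let $\tilde S$ be a smooth equivariant projective model of its preimage in $\mathfrak t\otimes K$. It is connected because a general $C_b$ is. By Lemma 4, it remains to show that $H^1(\tilde S,\mathfrak t)^W=0$.

Let $\Phi$ be a general fibre of $\tilde S\to X$. It is a $W$-cover of the projective line with coordinate $I_r$. The discriminant of $W$ has weighted degree $re_r$. It is nonzero at a regular eigenvector of a Coxeter element with eigenvalue $e^{2\pi i/e_r}$, and $I_1,\dots,I_{r-1}$ vanish there. So, up to a constant, the discriminant is monic of degree $r$ in $I_r$. Hence $\Phi$ has $r$ finite branch points, each with a reflection as local monodromy.

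The monodromy group of the general fibre $\Phi$ is normal in $W$ and nontrivial. Since $\mathfrak t$ is irreducible, this group fixes no nonzero vector. Thus $H^0(\Phi,\mathfrak t)^W=0$, and by duality $H^2(\Phi,\mathfrak t)^W=0$. The Euler characteristic formula now gives
$$\dim H^1(\Phi,\mathfrak t)^W=-2r+\sum_{x\in\mathbb P^1}\operatorname{codim}(\text{local invariants at }x)\le-2r+r+r=0 .$$
The Leray sequence for $\tilde S\to X$ gives $H^1(\tilde S,\mathfrak t)^W=0$.

In the remaining case $g=2$ and $\mathfrak g_{\mathbb C}=\mathfrak{sl}_2$. Write $X$ as $z^2=P(x)$. Then $b=q(x)\,dx^2/P(x)$ with $\deg q\le2$, and $C_b$ has function field $\mathbb C(x,\sqrt P,\sqrt q)$. The curve $w^2=q$ is rational, so $\mathcal H_b$ is the first cohomology of the curve $w^2=Pq$.

Apply Lemma 4 to the quadric cone, whose hyperplane sections are $y=q(x)$, with the double cover $w^2=P(x)y$ and the sign representation. This cover is a rational surface, so it has no first cohomology. ∎

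Since the family is not isotrivial, some fibre $X$ has a Kodaira–Spencer class $\mu\ne0$.

The base $B$ is the product of the bases for the simple factors of $\mathfrak g$. By Lemma 5, $\mathcal H$ is a sum of irreducible local systems, one for each factor. They are pairwise non-isomorphic, because each has nontrivial monodromy only along its own factor of $B$. So every local subsystem is a sum of some of them.

The function $H_\mu$ is linear on $B$. By Serre duality it is nonzero on the copy of $H^0(X,K^2)$ in each factor. Its Hamiltonian vector field therefore has a nonzero component in each factor of the Prym variety. Hence $\mathcal W=0$ in Lemma 3, and (D) holds. Proposition 2 gives weak mixing.

The measure has full support, so almost every orbit is dense in $M$. The corresponding component of $\mathfrak X(G_{\mathbb C})$ is irreducible [Li]. Its smooth locus contains $M$ as a totally real submanifold of maximal dimension, so $M$ is Zariski dense in it. This proves Theorem A. ∎

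## 6. The Hitchin system in genera zero and one

We now work in the punctured case and fix $X$. The aim is the following statement.

**Proposition 6.** *If $\operatorname{tr}\varphi^2$ is not identically zero on $T^*M$, then (D) holds for the set of all classes $\mu$.*

We allow reducible and non-reduced spectral curves throughout.

### Characteristic polynomials

Let $n_{i1},n_{i2},\dots$ be the eigenvalue multiplicities at the puncture $p_i$. A point of $M$ is a stable parabolic bundle $E$ of fixed determinant. It has a flag at $p_i$ with these graded dimensions. A Higgs field is a trace-free map $\varphi:E\to E\otimes K(D)$ whose residues strictly lower the flags.

Let $N_i$ be the convex piecewise linear function on $[0,n]$ interpolating
$$N_i\Big(\sum_k\min(n_{ik},s)\Big)=s,\qquad s=0,\dots,n_i^{\max}.$$
For $1\le j\le n$ put
$$\ell_i(j)=\lceil N_i(j)\rceil=\lfloor N_i(j-1)\rfloor+1,\qquad L_j=K^j\Big(\sum_i(j-\ell_i(j))p_i\Big).$$
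In particular $L_1=K$. Since $\sum_j\ell_i(j)=\frac12\sum_kn_{ik}(n_{ik}+1)$, Riemann–Roch gives
$$d=(n^2-1)(g-1)+\tfrac12\sum_i\Big(n^2-\sum_kn_{ik}^2\Big)=\sum_{j=2}^n\chi(L_j).\tag{4}$$

The characteristic polynomial $h(\varphi)$ lies in the affine space
$$\Lambda=\Big\{\lambda^n+\sum_{j\ge2}a_j\lambda^{n-j}:\ a_j\in H^0(L_j)\Big\}.$$
This is shown in [BK], and can be seen directly. Write $\varphi=\varphi_0(z)\,dz/z$ in a frame adapted to the flag. Suppose that a monomial in a principal $j\times j$ minor of $\varphi_0$ has $s$ factors outside the strictly block triangular positions. These factors vanish at $z=0$. Removing them cuts the cycles of the permutation into $s$ chains, each meeting each block at most once. Hence $j\le\sum_k\min(n_{ik},s)$, which means $s\ge\ell_i(j)$.

### Action-angle variables

For $b\in B$, let $\hat C_b$ be the spectral curve in the total space of $K(D)$. A Higgs bundle over $b$ is a sheaf on $\hat C_b$, with flags given by subsheaves. Let $P_b$ be the identity component of the kernel of the norm map $\operatorname{Pic}^0(\hat C_b)\to\operatorname{Pic}^0(X)$. It acts on these Higgs bundles by tensor product.

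We use the standard description of the Hitchin flows [Hi, LM]. For $\sigma\in H^1(X,K(D)^{-j})$, the Hamiltonian $\langle\sigma,\operatorname{tr}\varphi^{j+1}\rangle/(j+1)$ generates regluing by the trace-free part of $\sigma\varphi^j$. Thus the Hitchin vector fields are exactly the infinitesimal action of $P_b$. The Hamiltonian $H_\mu$ corresponds to $\mu\lambda\in H^1(\hat C_b,\mathcal O)$.

**Lemma 7.** *A general $E$ has no nonzero nilpotent Higgs field, and $\dim B=d$. If $g=1$, then $B=\Lambda$ and the general spectral curve is reduced.*

*Proof.* The first assertion follows by Laumon's argument [La]. Suppose that a variety of pairs $(E,\varphi)$, with $\varphi\ne0$ nilpotent, dominates $M$. Shrink it so that it submerses onto its image and the kernels of the powers of $\varphi$ form subbundles in constant position relative to the flags.

Every first-order deformation of $E$ is then represented by a cocycle preserving these kernels. The product of such a cocycle with $\varphi$ has trace zero. By Serre duality $\varphi=0$, a contradiction.

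So $h$ is finite on a general cotangent space, and $\dim B\ge d$. The Hitchin Hamiltonians commute, so $\dim B\le d$.

If $g=1$, some boundary class is noncentral because $d>0$. Hence $L_j$ is the line bundle of a nonzero effective divisor for each $j\ge2$. By (4), $\dim\Lambda=d$. Finally, $\Lambda$ contains the reduced polynomial $\lambda^n-(dx)^n$, where $dx$ is a holomorphic form. ∎

Let $C_b$ be the normalisation of the reduced spectral curve; it may be disconnected. Let $J_b$ be the identity component of the kernel of $\operatorname{Pic}^0(C_b)\to\operatorname{Pic}^0(X)$. Write $\operatorname{Tr}$ for the trace from $C_b$ to $X$. The holomorphic one-forms on $J_b$ are the trace-free ones on $C_b$.

**Lemma 8.** *The $P_b$-orbit of a general point of $T^*M$ is an abelian variety of dimension $d$, isogenous to $J_b$. The map $\dot b\mapsto\partial_{\dot b}\lambda$ is an isomorphism from $T_bB$ onto the trace-free holomorphic one-forms on $C_b$.*

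*Proof.* Over a dense smooth open subset of $B$, the curves $C_b$ form a smooth proper family. The tautological one-form $\lambda$ is holomorphic on its total space. Indeed, over a puncture $\lambda=w\,dz/z$, where $w$ is regular and vanishes wherever $z$ does.

Contracting $d\lambda$ with local lifts of $\dot b$ gives a holomorphic one-form on $C_b$. It is the derivative $\partial_{\dot b}\lambda$ over a fixed point of $X$. Its trace is zero: for $g=0$ there are no holomorphic forms on $X$, and for $g=1$ the roots are distinct and sum to zero. It vanishes only if $\dot b=0$. Hence $\dim J_b\ge d$.

By Lemma 7, the orbit $A=P_b/\mathrm{Stab}$ has dimension $d$. Pullback gives a surjection $P_b\to J_b$. The pullback of the Higgs sheaf to $C_b$, modulo torsion, has rank between $1$ and $n$ on each component. Taking determinants shows that the image of the stabiliser in $J_b$ is killed by $n!$.

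So $A$ surjects onto a quotient of $J_b$ by a finite group. The dimensions must agree, and both assertions follow. ∎

The points of $A$ whose underlying parabolic bundle is stable form a Zariski open set. Lemmas 7 and 8 therefore give properties 1 and 2 of (D).

### The image in genus zero

A *type* is a rank $n'$ together with multiplicities at each puncture, where zero multiplicities are allowed. Define $L_j'$, $\Lambda'$ and $d'$ from a type by the formulas above. The linear span of $\Lambda'$ defines a rational map $f$ from the total space of $K(D)$ to projective space. Its affine coordinates are the functions $a/\lambda^j$ with $a\in H^0(L_j')$.

**Lemma 9.** *Let $g=0$, and suppose that $H^0(L_2')$ and $H^0(L'_{n'})$ are nonzero. Then one of the following holds.*

1. *The image of $f$ is a surface, the general member of $\Lambda'$ is irreducible, and $\dim\Lambda'=d'$.*
2. *There is a nonzero $q\in H^0(K^2(D))$ such that every member of $\Lambda'$ is a product of factors $\lambda^2-cq$, with $c\in\mathbb C$.*

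*Proof.* Choose $0\ne q\in H^0(L_2')$. It has at most simple poles. It is not the square of a meromorphic one-form, since that form would be holomorphic on $\mathbb P^1$.

Suppose that the image of $f$ is a curve. For $a\in H^0(L_j')$, the function $a^2/q^j$ on $\mathbb P^1$ is algebraic over $\mathbb C(q/\lambda^2)$, so it is constant. Thus $a=0$ for odd $j$, and $a\in\mathbb Cq^{j/2}$ for even $j$. This is case 2.

Suppose that the image is a surface. The system has no fixed component, since it contains $\lambda^{n'}$ and a polynomial not divisible by $\lambda$. By Bertini's theorem its general member is irreducible. Let $\pi:C\to\mathbb P^1$ be the normalisation of that member, and let $\lambda_1,\dots,\lambda_{n'}$ be its roots. For a local section $\eta$ of $\pi_*K_C$, with branches $\eta_k$, write
$$\sum_k\eta_k\prod_{l\ne k}(\lambda-\lambda_l)=\sum_{j=1}^{n'}R_j\lambda^{n'-j}.$$
Each $R_j$ is holomorphic away from $D$, because it is locally the trace of a holomorphic form.

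At $p_i$, measure orders in the frame $dz/z$, and use the functions $N_i,\ell_i$ of the given type. Each $\eta_k$ has positive order. The Newton polygon lies above $N_i$, so any product of $j-1$ roots has order at least $N_i(j-1)$. The order of $R_j$ is thus an integer greater than $N_i(j-1)$, and so is at least $\ell_i(j)$.

We obtain a map $\pi_*K_C\to\bigoplus_{j\ge1}L_j'$. By Lagrange interpolation it is generically an isomorphism, so it is surjective on $H^1$. Since $h^1(K_C)=1=h^1(L_1')$, we get $H^1(L_j')=0$ for $j\ge2$. Formula (4) gives $\dim\Lambda'=d'$. ∎

**Lemma 10.** *Let $g=0$ and $(E,\varphi)\in T^*M$. Give $E_0=\ker\varphi^n$ and $E'=E/E_0$ the induced flags and Higgs fields. If $E'\ne0$, its type satisfies $d'\le d$.*

*Proof.* This is Mukai's argument for sheaves on a K3 surface. For two parabolic Higgs bundles consider the complex
$$\mathcal C(E_1,E_2)=\big[\operatorname{ParHom}(E_1,E_2)\to\operatorname{SParHom}(E_1,E_2)\otimes K(D)\big].$$
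Its terms are the maps that preserve, respectively strictly lower, the flags. Its differential is the commutator with the Higgs fields. Serre duality gives $\mathbb H^i(E_1,E_2)^*\cong\mathbb H^{2-i}(E_2,E_1)$ [Yo]. By Riemann–Roch,
$$\dim\mathbb H^1(E,E)=2d,\qquad\dim\mathbb H^1(E',E')=2d'-2+2\dim\mathbb H^0(E',E')\ge2d'.$$

The Higgs field is nilpotent on $E_0$ and generically invertible on $E'$. So $\mathbb H^0(E_0,E')=0$, and dually $\mathbb H^2(E',E_0)=0$.

Let $\mathcal C_+\subset\mathcal C(E,E)$ be the subcomplex preserving $E_0$. The quotient by it is $\mathcal C(E_0,E')$, so $\mathbb H^1(\mathcal C_+)$ injects into $\mathbb H^1(E,E)$. The surjection $\mathcal C_+\to\mathcal C(E_0,E_0)\oplus\mathcal C(E',E')$ has kernel $\mathcal C(E',E_0)$, so it is surjective on $\mathbb H^1$. Hence $2d\ge2d'$. ∎

### Proof of Proposition 6

By Lemma 3, applied to the $J_b$ and the sections $\mu\lambda$, we must show that $\mathcal W=0$. By hypothesis these sections are not all zero. So it is enough to show that the local system $H^1(J_b)$ is irreducible. This will hold except in a few cases, which we treat directly.

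**Genus zero.** Apply Lemma 10 at a general point. It gives a type with $d'\le d$ and $B\subset\lambda^{n-n'}\Lambda'$. This type satisfies the hypotheses of Lemma 9.

In case 1 of that lemma, $d=\dim B\le\dim\Lambda'=d'\le d$. Hence $B=\lambda^{n-n'}\Lambda'$. Let $C$ be the normalisation of a general member $F$ of $\Lambda'$. Then $J_b$ is the Jacobian of $C$.

By Lemma 8, the forms $\dot F/F_\lambda$ with $\dot F\in T_F\Lambda'$ are exactly the holomorphic one-forms on $C$. So $f|_C$ is the canonical map. It is birational onto its image, or has degree two onto a rational curve. As $C$ is the preimage of a general hyperplane, $f$ has the same degree.

Apply Lemma 4 with the trivial group in degree one, and with $\mathbb Z/2$ and the sign representation in degree two. The surface $\tilde S$ is rational. In both cases $H^1(C)$ is irreducible.

In case 2, a general member of $B$ has the form
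$$\lambda^{k_0}\prod_{a=1}^l(\lambda^2-s_a^2q)^{k_a},\tag{5}$$
with the $s_a^2$ distinct and nonzero. Thus $d\le l$. The normalised curve $\lambda_0^2=q$ carries the holomorphic form $\lambda_0$, so its genus $g_0$ is positive. Lemma 8 gives $d=lg_0$. Therefore $g_0=1$, and the $s_a$ are local coordinates at a general point of $B$.

On the $a$-th component, $\lambda=s_a\lambda_0$. A flat rational class $c$ has $(1,0)$-part $(u_a\lambda_0)_a$ with constant $u_a$. It lies in $\mathcal W$ exactly when $\operatorname{Tr}(\lambda c^{1,0})\equiv0$, that is, when $\sum_au_as_a\equiv0$. This forces $c=0$.

**Genus one.** If $n=2$, the $H_\mu$ are all the Hitchin Hamiltonians, and there is nothing to prove. Let $n\ge3$ and trivialise $K$. Then $L_j=\mathcal O(D_j)$ with $0<D_2\le\dots\le D_n$. The field generated by the coordinates of $f$ contains $\lambda^{-2}$ and $\lambda^{-3}$. It is therefore generated by $\lambda$ and $H^0(\mathcal O(D_n))$.

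If $\deg D_n\ge3$, then $f$ is birational onto its image. If $\deg D_n=2$, the space $H^0(\mathcal O(D_n))$ is spanned by $1$ and a function $x$ of degree two. Then $f$ has degree two, and the hyperplane sections of its image are rational curves $P(\lambda)+xQ(\lambda)=0$. In both cases $\tilde S$ is birational to $X\times\mathbb P^1$, and Lemma 4 shows that $H^1(J_b)=H^1(C_b)/H^1(X)$ is irreducible.

If $\deg D_n=1$, all coefficients $a_j$ are constant. The curve $C_b$ consists of $n$ copies of $X$, given by $\lambda=s_a$, subject only to $\sum s_a=0$. A flat class has $(1,0)$-part given by constants $u_a$ with $\sum u_a=0$. As before, it lies in $\mathcal W$ only if $\sum u_as_a\equiv0$. This forces all $u_a$ to vanish. ∎

## 7. Proofs of Theorems B and C

Let $T$ be a smooth quasi-projective finite cover of the moduli space of pointed curves, carrying a universal family. Its monodromy lies in $\Gamma$, and every $\mu$ is a Kodaira–Spencer class. Propositions 2 and 6 give the following criterion:

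> $(*)$ If $\operatorname{tr}\varphi^2\not\equiv0$ for some $X$, then $\Gamma$ acts weakly mixingly on $M$.

**Proof of Theorem B.** Suppose that some boundary class is noncentral. We can then choose the $A_i$ so that the commutator $c$ required by the surface relation is noncentral. Diagonalise $c$ with equal eigenvalues adjacent. Let $b$ be the cyclic permutation matrix. Since $\det c=1$, there is a diagonal unitary $a$ with $[a,b]=c$. Rescale $a$ and $b$ into $SU(n)$.

No nontrivial cyclic shift fixes the diagonal of $c$. So the conjugates of $c$ by powers of $b$ separate the coordinates, and the representation is irreducible. Thus $M\ne\emptyset$, and $d>0$ by (4). Lemma 7 gives $B=\Lambda$, and $H^0(L_2)\ne0$. Hence $(*)$ applies.

Suppose that all classes are central. Then $\mathfrak X$ consists of pairs with $ab=\zeta ba$, for a root of unity $\zeta$ of some order $l$. Such a pair splits into $k=n/l$ irreducible summands. Each is determined by its pair of determinants in $U(1)^2$, and the product of these $k$ pairs is $1$. So $\mathfrak X$ is the quotient of $(U(1)^2)^{k-1}$ by the symmetric group $S_k$.

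The twists $(a,b)\mapsto(a,ba)$ and $(a,b)\mapsto(ab,b)$ generate the linear action of $SL_2(\mathbb Z)$ on this torus. Any hyperbolic element is mixing. ∎

**Proof of Theorem C(1).** Let $\gamma$ be a simple closed curve, and let $\sigma\in\mathfrak{su}(n)$ be a polynomial in $\rho(\gamma)$. Conjugating $\rho$ on one side of $\gamma$ by $\exp(s\sigma)$ gives a path in $M$. Call its velocity a *twist vector*.

By Goldman's formula [G1], the twist vectors span the same space as the Hamiltonian vectors of the real and imaginary parts of the functions $\operatorname{tr}\rho(\gamma)^k$. So they vanish everywhere exactly when the spectrum of $\rho(\gamma)$ is constant on $M$. In that case the Dehn twist about $\gamma$ acts trivially, because $\rho(\gamma)$ is a scalar times $\exp\sigma$ for such a $\sigma$.

The group $\Gamma$ is generated by twists about the curves with holonomies $A_iA_j$, $i<j$. Hence the action is trivial if these spectra are constant. A trivial action is not weakly mixing, since $d>0$.

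Finally, suppose that the action is not weakly mixing. By $(*)$, $\operatorname{tr}\varphi^2\equiv0$ for every $X$. By polarisation and (F3), the Kähler metric is then independent of $X$.

A twist vector is represented by $\sigma\,d\chi$, where $\chi$ rises from $0$ to $1$ across a collar of $\gamma$. The $L^2$ norm of this form can be made arbitrarily small by choosing $X$ with a collar of large modulus. By (F2), every twist vector is zero. So the spectra are constant. ∎

**Proof of Theorem C(2).** We have $\deg L_2=m-4\ge0$ and $\deg L_n=(m-2)n-\sum_in_i^{\max}\ge0$. So Lemma 9 applies to $\Lambda$ itself.

In case 1, $\dim\Lambda=d$, so $B=\Lambda$ and $\operatorname{tr}\varphi^2\not\equiv0$. In case 2, a general member of $B$ has the form (5). The argument following (5) used only Lemma 8, so the $s_a$ are again local coordinates. Hence $\operatorname{tr}\varphi^2=2q\sum k_as_a^2\not\equiv0$. In both cases $(*)$ applies.

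If two classes have simple spectrum, then $\sum n_i^{\max}\le2+(m-2)(n-1)\le(m-2)n$. ∎

**Proof of Theorem C(3).** The example is suggested by Katz's middle convolution of a rank three local system with three punctures. We work in $U(6)$; multiplying the $A_i$ by scalars gives an example in $SU(6)$.

Let $A_1,A_2,A_3$ each have the eigenvalue $1$ with multiplicity four, and two other simple eigenvalues. Let $A_4$ have two eigenvalues $a,b\ne1$, each of multiplicity three. Formula (4) gives $d=1$.

*Existence.* Choose general positive semidefinite $3\times3$ matrices $h_1,h_2$ of rank two. Scale them so that the largest eigenvalue of $h_1+h_2$ is $1$. Then $h_3=1-h_1-h_2$ is also positive semidefinite of rank two, and only scalars commute with all the $h_i$.

Write $h_i=V_i^*V_i$ with $V_i:\mathbb C^3\to\mathbb C^2$ surjective. Together the $V_i$ form an isometry $V:\mathbb C^3\to\mathbb C^6$. Let $\Pi_i$ be the projections onto the three summands $\mathbb C^2$, and put
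$$R=1+VV^*,\qquad\xi_i=R^{1/2}\Pi_iR^{1/2}\quad(i\le3),\qquad\xi_4=-R .$$
These matrices sum to zero. The first three have rank two, and the last has two eigenvalues of multiplicity three.

An operator commuting with all the $\xi_i$ commutes with $VV^*$ and the $\Pi_i$. It is therefore scalar on the image of $V$, and hence on $\mathbb C^6$. So at this point the sum map, from the product of the adjoint orbits to the trace-free Hermitian matrices, is a submersion.

By the implicit function theorem, for small $\varepsilon\ne0$ there is an irreducible solution of $A_1A_2A_3A_4=1$ with $A_j$ conjugate to $\exp(i\varepsilon\xi_j)$. The same theorem lets us make the eigenvalues other than $1$ general, subject to the determinant relation and the prescribed multiplicities.

*Triviality.* Take any irreducible solution in these classes. Let $c,c'$ be the eigenvalues of $A_3$ other than $1$. We compute the spectrum of $A_3A_4=(A_1A_2)^{-1}$.

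The common fixed space $F$ of $A_1$ and $A_2$ has dimension at least two and is fixed by $A_3A_4$. The fixed space of $A_3$ meets both eigenspaces of $A_4$, which gives the eigenvalues $a$ and $b$.

For $w\in F$ we have $(A_4-1)w=(A_3^{-1}-1)w$. So $A_4-1$ maps $F$ onto the two-dimensional image of $A_3-1$. Choose $w\in F$ such that $w'=(A_4-1)w$ is a $c$-eigenvector of $A_3$. By irreducibility, $w$ and $w'$ are independent.

Their span is invariant under $A_3$ and $A_4$, whose determinants on it are $c$ and $ab$. As $A_3A_4$ fixes $w$, its other eigenvalue there is $abc$. The same argument applies to $c'$. Since the eigenvalues are general, the spectrum is
$$1,\ 1,\ a,\ b,\ abc,\ abc'.$$

So the spectrum of $A_1A_2$ is constant. Applying this to $(A_3^{-1},A_2^{-1},A_1^{-1},A_4^{-1})$ shows that the spectrum of $A_2A_3$ is constant too. The two corresponding Dehn twists generate $\Gamma$, and by the proof of part 1 both act trivially. ∎

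**Genus zero with $M$ empty.** Partition the irreducible variety $\mathfrak X$ by the ranks and boundary classes of the irreducible summands. There are finitely many constructible pieces, so one has full measure. It is a product of irreducible loci of smaller rank, modulo permutations of identical factors.

A product of weakly mixing actions is weakly mixing. A positive-dimensional factor with trivial action gives nonconstant invariant functions. By Theorem C, $\Gamma$ is therefore ergodic on $\mathfrak X$ exactly when it acts nontrivially on every factor of positive dimension.
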